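# Extended plus closure equals completed plus closure for parameter ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(R,\mathfrak m)$ be an excellent local domain of mixed characteristic and dimension $d$, with F-finite residue field. We prove that $H^d_{\mathfrak m}(R^+)$ has no nonzero almost zero element. It follows that the extended plus closure of a parameter ideal $I$ is $I\widehat{R^+}\cap R$, which is the mixed characteristic analogue of Smith's theorem on tight closure. We deduce that BCM test ideals do not depend on the chosen perfectoid big Cohen–Macaulay algebra, and that the alteration test ideal is computed by a single alteration, without perturbation.

## 1. Introduction

Fix a prime $p$. For a domain $R$, let $R^+$ be its absolute integral closure and $\widehat{R^+}$ the $p$-adic completion of $R^+$. The letter $\epsilon$ ranges over positive rationals. *Parameters* means part of a system of parameters.

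Let $R$ be a local domain of mixed characteristic $(0,p)$. An element $z\in R$ lies in the *extended plus closure* $I^{epf}$ if there is $c\ne0$ with $c^\epsilon z\in(I,p^N)R^+$ for all $\epsilon$ and $N$. An element $\eta$ of an $R^+$-module is *almost zero* if there is $0\neq c\in R^+$ with $c^\epsilon\eta=0$ for all $\epsilon$. One may always take $c\in R$.

### Previous results

Let $y_1,\dots,y_{r+1}$ be parameters and $I=(y_1,\dots,y_r)$. For complete $R$ with F-finite residue field, Heitmann and Ma [HM1] proved that $(I:y_{r+1})\subseteq I^{epf}$. They also proved that every element of $H^i_{\mathfrak m}(R^+)$ is almost zero for $i<\dim R$. Jiang [J] strengthened their colon-capturing. Bhatt [Bh] proved that $\widehat{R^+}$ is a big Cohen–Macaulay algebra. Thus the lower local cohomology vanishes, and
$$(I:y_{r+1})\ \subseteq\ I\widehat{R^+}\cap R\ \subseteq\ I^{epf}.\tag{1}$$

This leaves open the top local cohomology, and whether the second inclusion is an equality. In characteristic $p$ the equality is Smith's theorem [Sm]. In mixed characteristic, the best results I know hold only up to small powers of $p$.

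* Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek [BMP2] identify the various test ideals up to small perturbation, for schemes of finite type over a DVR. Their motivating question asks for the unperturbed statement. They also leave open the openness of the splinter locus.
* Heitmann and Ma [HM2, §3] prove $p^\epsilon I^{epf}\subseteq IR^+$ when $R$ is complete, $I$ contains a power of $p$, and either $R[1/p]$ is regular or $I$ is generated by two parameters.

### New results

**Theorem A.** *Let $(R,\mathfrak m)$ be an excellent local domain of mixed characteristic and dimension $d$, with F-finite residue field. Then $H^d_{\mathfrak m}(R^+)$ has no nonzero almost zero element.*

This covers every ring in the main theorems of [HM1]. It gives an exact description of the closure appearing in their colon-capturing theorem.

**Theorem B.** *Let $R$ be as in Theorem A, and let $I$ be generated by parameters $y_1,\dots,y_r$. Then*
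$$I^{epf}=I\widehat{R^+}\cap R=R\cap\bigcap_N(I,p^N)R^+ .$$
*If $y_1,\dots,y_{r+1}$ are parameters, this ideal also equals $(I^{epf}:y_{r+1})$. If $I$ contains a power of $p$, then $I^{epf}=IR^+\cap R$.*

**Corollary C.** *Let $R$ be a complete local domain of mixed characteristic and dimension $d$, with perfect residue field. For every perfectoid big Cohen–Macaulay $R^+$-algebra $\mathcal B$, the map $H^d_{\mathfrak m}(R^+)\to H^d_{\mathfrak m}(\mathcal B)$ is injective. Hence the test ideals $\tau_{\mathcal B}(R,\Delta)$ of [MS] do not depend on $\mathcal B$. If $R$ is a $\mathbb Q$-Gorenstein splinter, then $R$ is BCM-regular.*

For a normal Gorenstein domain $R$ and an alteration $Y\to\operatorname{Spec}R$, let $\mathfrak b_Y\subseteq R$ be the image of the trace map $H^0(Y,\omega_{Y/R})\to R$. Put $\tau_{\rm alt}(R)=\bigcap_Y\mathfrak b_Y$. The next result answers the motivating question of [BMP2] in the setting of that paper.

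**Corollary D.** *Let $R$ be a normal Gorenstein domain, flat and of finite type over a DVR of mixed characteristic. Then $\tau_{\rm alt}(R)=\mathfrak b_Y$ for a single alteration $Y$. The formation of $\tau_{\rm alt}$ commutes with inverting an element, and the splinter locus of $R$ is open.*

### Method

As in [Sm], [HL] and [Bh], we show that the Frobenius orbit of an offending class spans a module of finite length, and then apply Artin–Schreier theory. We use Bhatt's theorem and do not reprove it.

Frobenius exists only after tilting, where Noetherian finiteness is lost. We recover finiteness on the regions $U_m=\{|g|\ge|p|^m\}$ used by André [An], where $g$ is a discriminant. These regions tilt to perfections of Noetherian spaces, as in the theory of $(\varphi,\Gamma)$-modules [KL]. The main step, Proposition 4.1, shows that one fixed $U_m$ already detects vanishing in $R^+$. It is a quantitative relative of the purity theorem for Kummer étale cohomology [DLLZ].

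## 2. Inputs and reductions

We use the basic theory of perfectoid spaces and the v-topology [Sc1, Sc2]. We use Popescu's theorem that regular maps are filtered colimits of smooth maps, and its consequence, Artin approximation for excellent henselian local rings. We also use the following five results.

**(I1)** [Bh, Theorem 1.1], [BMP1, §2]. If $R$ is an excellent local domain of mixed characteristic, every system of parameters is a regular sequence on $\widehat{R^+}$. In particular, $\widehat{R^+}$ is flat over $R$ if $R$ is regular.

**(I2)** [Bh, Theorem 3.1], in colimit form. Let $R$ be a $p$-torsion-free Noetherian domain, $Y\to\operatorname{Spec}R$ an alteration, and $Y^+$ the absolute integral closure of $Y$. Then $R^+/p\simeq R\Gamma(Y^+,\mathcal O/p)$.

**(I3)** [BS, §10, in particular Theorem 10.9]. Let $D$ be a perfectoid ring, $g\in D$, and $J=\ker(D\to(D/g)_{\rm perfd})$. Then $J=J^2$ modulo $p$. For a perfectoid $D$-algebra $D'$, the $p$-completion of $D'/JD'$ is perfectoid, hence reduced. Therefore
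$$\sqrt{gD'}\subseteq JD'+pD'.\tag{2}$$
Let $T$ be a finite, finitely presented $D$-algebra with an action of a finite group $G$, such that $T[1/g]$ is a $G$-torsor over $D[1/g]$. Then there is an initial perfectoid $T$-algebra $T_{\rm perfd}$. Put $\bar T=T_{\rm perfd}/p$. Multiplication by any $a\in J$ on $\bar T$ factors through a finite free $D/p$-module. The map $\bar T\otimes_D\bar T\to\prod_G\bar T$ has kernel and cokernel killed by $J$.

**(I4)** [ČS, Theorem 2.2.7]. Let $R$ be a complete local domain of mixed characteristic, and let $Z$ be the closed point of $\operatorname{Spec}R^+$. Étale cohomology with supports is invariant under tilting:
$$R\Gamma_Z(\operatorname{Spec}R^+,\mathbb F_p)\simeq R\Gamma_Z(\operatorname{Spec}(\widehat{R^+})^\flat,\mathbb F_p).$$

**(I5)** [T, Theorem 1.1]. Let $Y_0$ be an integral excellent $\mathbb Q$-scheme, and let $Z\subsetneq Y_0$ be a closed set containing the singular locus. There is a blow-up with centre in $Z$ that is regular and on which the preimage of $Z$ is a normal crossings divisor. After further blow-ups of strata, the crossings are strict.

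By (I1), $H^d_{\mathfrak m}(R^+)$ is the increasing union of the modules $R^+/(y_1^j,\dots,y_d^j)R^+$, for any system of parameters $y$. So Theorem A is equivalent to the following statement:

> For every ideal $I$ generated by a full system of parameters, $R^+/IR^+$ has no nonzero almost zero element.

By a theorem of Kunz, $R/p$ is F-finite. Hence the hypotheses of Theorem A pass to $R_Q$ for every prime $Q\ni p$.

The next lemma adapts an argument of [Sm].

**Lemma 2.1.** *Let $R\subseteq R'$ be domains such that every finitely generated $R$-subalgebra of $R'$ has an $R$-algebra map to $R^+$. Then $IR'^+\cap R^+=IR^+$ for every ideal $I\subseteq R$.*

*Proof.* Let $z=\sum y_ia_i\in R^+$ with $y_i\in I$ and $a_i\in R'^+$. Choose a finitely generated $R$-subalgebra $D\subseteq R'$ over which the $a_i$ are integral. A map $D\to R^+$ extends to the integral extension $D[a_1,a_2,\dots]$. The extension sends $z$ to a conjugate of $z$ lying in $IR^+$. Since $IR^+$ is stable under $\operatorname{Aut}(R^+/R)$, we get $z\in IR^+$. ∎

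**Proposition 2.2.** *To prove Theorem A in dimension $d$, it suffices to treat*
$$A=V[[x_1,\dots,x_n]],\qquad V=W(k)[\zeta_{p^2}],\qquad n=d-1,$$
*with $k$ algebraically closed.*

*Proof.* It suffices to work after localizing at each maximal ideal of $R^+$. Such a localization is $R_1^+$, where $R_1$ is the henselization of the normalization of $R$ at a maximal ideal. The ring $R_1$ is excellent, normal and of dimension $d$. By Artin approximation, Lemma 2.1 applies to $R_1\subseteq\widehat{R_1}$. So we may assume $R$ is complete.

Finite extensions do not change $R^+$. So we may assume $R=C[[x_1,\dots,x_n]]$, where $C$ is a Cohen ring with F-finite residue field $k_0$. Let $k=\overline{k_0}$ and $R'=W(k)[[x]]$. Let $b_1,\dots,b_s\in C$ lift a $p$-basis of $k_0$.

The ring $C$ is $p$-adically formally étale over $\mathbb Z[b]$. Hence $b_i\mapsto[\bar b_i]+T_i$ defines a map $C\to W(k)[[T_1,\dots,T_s]]$ lifting $k_0\subseteq k$. The target is formally smooth over $\mathbb Z[b]$, and therefore over $C$. So $R\to R'[[T]]$ is formally smooth, hence regular [St, Tag 07PM].

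Write $R'[[T]]=\varinjlim D_j$ with $D_j$ smooth over $R$ and equipped with compatible lifts of the $T_i$. Then $R'=\varinjlim D_j/(T)$. At the prime of $D_j$ below the maximal ideal, $p,x,T$ is part of a regular system of parameters, because this holds in $R'[[T]]$. So $D_j/(T)$ is flat over $R$ at that prime.

Since $R$ is henselian, $D_j/(T)$ maps to a finite flat local $R$-algebra (EGA IV, 17.16.2), and hence to $R^+$. Lemma 2.1 now reduces us to $R'$, of which $A$ is a finite extension. ∎

We prove Theorem A by induction on $d$. If $d=1$, then $A^+$ is a valuation ring of rank one and the claim is clear. **In §§3–5, $(A,\mathfrak m)$ is as in Proposition 2.2, $d\ge2$, and Theorem A holds in smaller dimension.**

## 3. Algebraic preparations

Put $\pi=\zeta_{p^2}-1$. It is a uniformizer of $V$, and $\pi^p\mid p$. Let $K$ be the completion of $V[1/p](\mu_{p^\infty})$, and let $\mathfrak m_K$ be the maximal ideal of $\mathcal O_K$. The rings
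$$A_e=A[\zeta_{p^{e+2}},(1+x_1)^{1/p^e},\dots,(1+x_n)^{1/p^e}]\subseteq A^+$$
are regular local. The $p$-completion $A_\infty$ of their union is perfectoid. Its tilt $P_\infty$ is the $t$-adically completed perfection of $P=k[[t,X_1,\dots,X_n]]$, where
$$1+t=(\zeta_{p^2},\zeta_{p^3},\dots),\qquad 1+X_i=(1+x_i,(1+x_i)^{1/p},\dots).$$
The isomorphism $P_\infty/t^p\cong A_\infty/\pi^p$ sends $t$ to $\pi$ and $X_i$ to $x_i$.

The group $\Gamma=\mathbb Z_p^n$ acts on $A_\infty$, fixing $A$ and $\mathcal O_K$. Its standard generator $\gamma_i$ multiplies $1+X_i$ by $(1+t)^{p^2}$ and fixes the other variables.

The letter $q$ always denotes a power $p^f$ with $f\geq 0$. Put $\Lambda_q=k[[X_1^q,\dots,X_n^q]]$, and identify $\Lambda_1$ with $A/\pi$.

Put $B=\widehat{A^+}$. By (I1), $t,X_1,\dots,X_n$ is a regular sequence on $B^\flat$. The module
$$M=H^d_{(t,X)}(B^\flat)=H^n_{(X)}(B^\flat[1/t]/B^\flat)$$
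has a bijective Frobenius $\varphi$. Its $t$-torsion is $M[t]\cong H^n_{(x)}(A^+/\pi)$.

**Lemma 3.1.** *$M$ has no nonzero finite-dimensional $\varphi$-stable $k$-subspace.*

*Proof.* Such a subspace is spanned by fixed vectors, since $\varphi$ is injective and $k$ is algebraically closed. By the Artin–Schreier sequence and (I4), $M^{\varphi=1}$ is a quotient of $H^d_Z(\operatorname{Spec}A^+,\mathbb F_p)$. All local rings of $A^+$ are strictly henselian, so this group can be computed in the Zariski topology. It vanishes because a constant sheaf on an irreducible space is flasque. ∎

Let $S\subseteq A^+$ be the normalization of $A$ in a finite Galois extension with group $G$. Choose $0\ne g\in pA$ with $S[1/g]$ étale over $A[1/g]$. Put
$$S_\infty=(S\otimes_AA_\infty)_{\rm perfd},\qquad J=\ker(A_\infty\to(A_\infty/g)_{\rm perfd}).$$
There is a natural map $S_\infty\to B$. The group $\Gamma$ preserves $J$ and acts on $S_\infty$, fixing $S$. The following is a variant of [CLM, Lemma 5.1.6].

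**Lemma 3.2.** *Let $L$ be a finitely generated $A/p$-module, $u\in L\otimes_AS$, and $0\neq c\in A$. Suppose $c^\epsilon u\in\mathfrak m^j(L\otimes_AA^+)$ for all $\epsilon$ and $j$. Then $Ju=0$ in $L\otimes_AS_\infty$. In particular, $u$ is almost zero in $L\otimes_AA^+$.*

*Proof.* Every $G$-conjugate of $u$ satisfies the same hypothesis. By (I3), the map
$$(L/\mathfrak m^jL)\otimes_AS_\infty\otimes_{A_\infty}B\longrightarrow\prod_G(L/\mathfrak m^jL)\otimes_AB$$
has kernel killed by $J$. This kernel contains $u\otimes c^\epsilon$.

Fix $a\in J$ and an $A_\infty$-linear map $\lambda:S_\infty/p\to A_\infty/p$. The element $v=a(1\otimes\lambda)(u)$ lies in $L\otimes_AA_e$ for some $e$. By the previous paragraph, $c^\epsilon v\in\mathfrak m^j(L\otimes A^+)$ for all $\epsilon$ and $j$.

For small $\epsilon$ we have $c^\epsilon\notin\mathfrak m_{A_e}A^+$, as one sees from a real valuation centred on the maximal ideal. Since $A^+/p$ is flat over $A_e/p$, the map $A_e/p\to A^+/p$ sending $1$ to $c^\epsilon$ is then pure. Hence $v\in\bigcap_j\mathfrak m^j(L\otimes A_e)=0$.

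So $J$ kills $(1\otimes\lambda)(u)$ for every $\lambda$. The factorizations through free modules in (I3) give $J^2u=0$, and hence $Ju=0$. Finally, (2) applied to $B$ gives $g^\epsilon u=0$ in $L\otimes A^+$. ∎

The next lemma is the only place where the induction hypothesis is used.

**Lemma 3.3.** *Let $\mathcal L$ be a bounded complex of finitely generated $\Lambda_1$-modules, and let $\mathcal L\to A^+/\pi$ be a morphism in $D(\Lambda_1)$. In the image of $H^n_{(x)}(\mathcal L)\to H^n_{(x)}(A^+/\pi)$, the elements killed by $\mathfrak m_K$ form a $\Lambda_1$-module of finite length.*

*Proof.* We first claim that, for a finitely generated $\Lambda_1$-module $L$, every almost zero element of $L\otimes_AA^+$ is killed by a power of $\mathfrak m$.

Put $L'=L/H^0_{\mathfrak m}(L)$. It suffices to show that $L'\otimes A^+$ has no nonzero almost zero element. Otherwise it has one whose annihilator in $A$ is a prime $Q\ni\pi$. By flatness this element lies in $\operatorname{Hom}(A/Q,L')\otimes A^+$, so $Q\ne\mathfrak m$. The element survives localization at $Q$, where this module becomes a direct sum of copies of $A_Q^+/QA_Q^+$. As $QA_Q$ is a parameter ideal, this contradicts the induction hypothesis. The claim follows.

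The complex $\mathcal L$ is perfect, and $A^+/\pi$ is a filtered colimit of finite free $\Lambda_1$-modules. So the given morphism factors through a finite free module $F$, and we may assume $\mathcal L=F$.

Let $\mathbf E=H^n_{(x)}(\Lambda_1)$, the injective hull of $k$. Let $N\subseteq F\otimes\mathbf E$ consist of the elements whose image in $\mathbf E\otimes A^+$ is killed by $\mathfrak m_K$. Its Matlis dual $L$ is a quotient of $F^*$. The map $F\to A^+/\pi$ gives an element $u\in L\otimes A^+$, and the map $N\to\mathbf E\otimes A^+$ is pairing with $u$.

By flatness,
$$\operatorname{Hom}(N[\mathfrak m^j],\mathbf E\otimes A^+)=(L/\mathfrak m^jL)\otimes A^+ .$$
Thus $p^\epsilon u\in\mathfrak m^j(L\otimes A^+)$ for all $\epsilon$ and $j$. By Lemma 3.2, applied to a large enough $S$, the element $u$ is almost zero. By the claim, it is killed by a power of $\mathfrak m$. So the image of $N$ is Artinian and killed by a power of $\mathfrak m$. It therefore has finite length. ∎

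## 4. A fixed region away from the discriminant detects vanishing

### 4.1 Notation

Give $A$ and $S$ the $p$-adic topology. Put
$$\mathcal A=\operatorname{Spa}(A[1/p],A),\qquad\mathcal S=\operatorname{Spa}(S[1/p],S),\qquad U_m=\{|g|\ge|p|^m\}\subseteq\mathcal S.$$
When we take cohomology of a locally Noetherian adic space over $V[1/p]$, we mean the v-cohomology of its diamond after base change to $K$. With this convention, $\operatorname{Spa}(A_\infty[1/p],A_\infty)\to\mathcal A$ is a $\Gamma$-torsor.

The superscript $\circ\circ$ denotes topologically nilpotent elements. On perfectoid spaces over $K$, define the v-sheaves
$$\mathcal G_q=t^{-q}\mathcal O^{\flat\circ\circ}/\mathcal O^{\flat\circ\circ}.$$
The sheaf $\mathcal O^{\flat+}$ is almost acyclic on affinoid perfectoids. Hence $\mathcal O^{\flat\circ\circ}$ and $\mathcal G_q$ are acyclic on them. For $q=1$ and $q=p$, multiplication by $t^q$ identifies $\mathcal G_q$ with $\mathcal O^{\circ\circ}/\pi^q\mathcal O^{\circ\circ}$.

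There are inclusions $\mathcal G_q\subseteq\mathcal G_{pq}$ and Frobenius isomorphisms $\varphi:\mathcal G_q\cong\mathcal G_{pq}$. Over $\mathcal A$, the sheaf $\mathcal G_1$ is a $\Lambda_1$-module. Transport by Frobenius makes $\mathcal G_q$ a $\Lambda_q$-module. Over $A_\infty$ this structure comes from $\Lambda_q\subseteq P$.

For a small v-stack $Z$ over $\mathcal A$, put
$$\mathsf H_q(Z)=H^n\big(R\Gamma_{(X^q)}R\Gamma(Z,\mathcal G_q)\big),\qquad\mathsf H(Z)=\varinjlim_q\mathsf H_q(Z),$$
where the colimit is along the inclusions. Then $\mathsf H(Z)$ is an $\mathcal O_{K^\flat}$-module with a bijective semilinear Frobenius.

Let $U_{m,\infty}$ be the pullback of the $\Gamma$-torsor to $U_m$. It is finite étale over a rational subset of $\operatorname{Spa}(A_\infty[1/p],A_\infty)$, hence affinoid perfectoid. Put
$$\widetilde E_m=\mathcal O^\flat(U_{m,\infty}),\qquad\widetilde L_m=\widetilde E_m/\widetilde E_m^{\circ\circ}.$$
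Write $\operatorname{Kos}=R\Gamma(\mathbb Z^n,-)$ for the Koszul complex on the $\gamma_i-1$. It computes continuous $\Gamma$-cohomology of discrete $p$-torsion modules. So
$$R\Gamma(U_m,\mathcal G_q)=\operatorname{Kos}(\widetilde L_m[t^q]).\tag{3}$$

### 4.2 The statement

By (I5), there is a blow-up $Y\to\operatorname{Spec}S$ with the following properties. It is an isomorphism over $g\ne0$, the scheme $Y[1/p]$ is regular, and the zero set of $g$ in $Y[1/p]$ is a strict normal crossings divisor $\bigcup D_j$. Nothing is required of the special fibre.

Let $\mathcal Y$ be the adic generic fibre of the $p$-completion of $Y$. It is quasi-compact and quasi-separated. By properness, $\mathcal Y\to\mathcal S$ is an isomorphism over $g\neq0$. So $U_m\subseteq\mathcal Y$.

Let $\sqrt{\mathcal Y}\to\mathcal Y$ be the v-stack over $K$ of compatible systems of $p$-power roots of the pairs $(\mathcal O(D_j),1)$, each a line bundle with a section. It is an isomorphism over each $U_m$. Suppose the components $D_j$ meeting an open set have equations $w_1,\dots,w_r$ there. Over that open set, $\sqrt{\mathcal Y}$ is obtained by adjoining all $w_i^{1/p^e}$ and taking the stack quotient by $\mathbb Z_p(1)^r$.

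**Proposition 4.1.**

*(a) The natural maps $R\Gamma(\mathcal S,\mathcal G_q)\to t^{-q}B^\flat/B^\flat$ factor through $R\Gamma(\sqrt{\mathcal Y},\mathcal G_q)$, compatibly with module structures, inclusions and Frobenius. In particular, we get maps $\mathsf H(\mathcal S)\to\mathsf H(\sqrt{\mathcal Y})\to M$.*

*(b) There are $m_0<m_1$ such that, for every $q$, the map*
$$R\Gamma(\sqrt{\mathcal Y},\mathcal G_q)\to R\Gamma(U_{m_0},\mathcal G_q)$$
*has a left inverse in $D(\Lambda_q)$, and the restriction $R\Gamma(U_{m_1},\mathcal G_q)\to R\Gamma(U_{m_0},\mathcal G_q)$ factors through it. In particular, $\mathsf H(\sqrt{\mathcal Y})\to\mathsf H(U_{m_0})$ is injective.*

The proof needs two local lemmas. The first is a version of Kiehl's tubular neighbourhood theorem. Let $\mathbb D$ be the closed unit disc.

**Lemma 4.2.** *Every point of $\mathcal Y$ has arbitrarily small open neighbourhoods isomorphic over $V[1/p]$ to $Z\times\mathbb D^r$, with $Z$ affinoid, such that the coordinates $w_1,\dots,w_r$ are equations for the components $D_j$ meeting the neighbourhood.*

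*Proof.* Let $\operatorname{Spec}T\subseteq Y[1/p]$ be an affine neighbourhood of the support of the point. Shrink it so that it meets only the components through that support, and so that these have equations $y_1,\dots,y_r$.

We first construct derivations. Write $T$ as a quotient of $T'=A[1/p][s_1,\dots,s_l]$. Let $\mathfrak n$ be a maximal ideal of $T'$ containing the support. Its residue field is finite over $V[1/p]$, and the minimal polynomials of the residues of the $x_i$ are distinguished polynomials.

By Weierstrass division, the quotient of $T'$ by the minimal polynomials of all the $x_i$ and $s_j$ is finite étale over $V[1/p]$. So these polynomials form a regular system of parameters at $\mathfrak n$. Their Jacobian with respect to $\partial/\partial x_i,\partial/\partial s_j$ is invertible at $\mathfrak n$. The same therefore holds for every regular system of parameters at $\mathfrak n$.

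Choose such a system containing local equations for $\operatorname{Spec}T$ and lifts of the $y_i$. Inverting its Jacobian gives dual derivations. They commute, because their brackets lie in the span of the $\partial/\partial x_i,\partial/\partial s_j$ and kill the chosen parameters. After shrinking $\operatorname{Spec}T$ around $\mathfrak n$, we obtain commuting $V$-linear derivations $\partial_1,\dots,\partial_r$ of $T$ with $\partial_iy_j=\delta_{ij}$. On $A$ they are $T$-linear combinations of the $\partial/\partial x_i$.

Our point has a basis of affinoid neighbourhoods with rings $F=\widehat{T_0}[1/p]$. Here $T_0$ is a finitely generated $A$-algebra, $\operatorname{Spec}T_0[1/p]$ is open in $\operatorname{Spec}T$, and $F^+$ is the integral closure of $\widehat{T_0}$. Choose $b$ with $p^b\partial_i(T_0)\subseteq T_0$ for all $i$. The $\partial_i$ then extend continuously to $F$.

Put $N=b+2$ and $\bar F=F/(y)$. For $f\in F$, define
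$$\alpha(f)=\sum_\nu\frac{\overline{\partial^\nu f}}{\nu!}(p^Nw)^\nu\in\bar F\langle w\rangle,\qquad\beta(f)=\sum_\nu\frac{\partial^\nu f}{\nu!}(-y)^\nu\in F\langle y/p^N\rangle .$$
The numbers $p^{2|\nu|}/\nu!$ are $p$-integral and tend to $0$. So both series converge and respect the rings of definition. By the Leibniz rule, $\alpha$ and $\beta$ are ring maps.

We have $\alpha(y_i)=p^Nw_i$ and $\beta(y_i)=0$. So $\alpha$ extends to $F\langle y/p^N\rangle$. Also $\beta$ induces a map $\bar F\langle w\rangle\to F\langle y/p^N\rangle$ with $w\mapsto y/p^N$. The binomial identity shows that these two maps are mutually inverse. Hence $\{|y_i|\le|p|^N\text{ for all }i\}$ is a neighbourhood of the required form. ∎

Let $\mathbb D_\infty$ be the perfectoid disc over $K$ with coordinates $w^{1/p^e}$. Put $\sqrt{\mathbb D}=[\mathbb D_\infty/\mathbb Z_p(1)]$. It contains the annuli $\mathbb A_m=\{|p|^m\le|w|\le1\}$.

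**Lemma 4.3.** *For a small v-stack $Z$ over $K$, let $\mathcal Q_m(Z)$ be the cone of*
$$R\Gamma(Z\times\sqrt{\mathbb D},\mathcal G_1)\to R\Gamma(Z\times\mathbb A_m,\mathcal G_1).$$
*Then $\mathcal Q_{m+2}(Z)\to\mathcal Q_m(Z)$ is zero.*

*Proof.* Choose $\varrho\in\mathcal O_K$ with $|\varrho|=|p|$ and with compatible $p$-power roots. For $a=j/p^e$, write $\zeta^a=\zeta_{p^e}^j$. All exponents below lie in $\mathbb Z[1/p]$.

Suppose first that $Z$ is affinoid perfectoid. The sections of $\mathcal G_1=\mathcal O^{\circ\circ}/\pi$ on $Z\times\mathbb D_\infty$ are $\bigoplus_{a\ge0}\mathcal G_1(Z)w^a$. On the preimage of $Z\times\mathbb A_m$ they are
$$\bigoplus_{a\ge0}\mathcal G_1(Z)\,w^a\ \oplus\ \bigoplus_{a>0}\mathcal G_1(Z)\,(\varrho^m/w)^a .$$
Take $\mathbb Z_p(1)$-cohomology. Functorially in $Z$, the cone is given by the sections of the complex of sheaves
$$\bigoplus_{a>0}\big[\mathcal G_1\xrightarrow{\ \zeta^{-a}-1\ }\mathcal G_1\big].\tag{4}$$
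By descent, $\mathcal Q_m(Z)$ is $R\Gamma(Z,-)$ of (4) for every $Z$. The transition map from $m+2$ to $m$ is multiplication by $\varrho^{2a}$ on the summand $a$.

If $a$ is an integer, $\varrho^{2a}$ kills $\mathcal G_1$. Otherwise $a$ has denominator $p^e>1$. With $v(p)=1$, we then have
$$v(\zeta^{-a}-1)=\frac1{p^{e-1}(p-1)}\le\frac2{p^e}\le2a .$$
So multiplication by $\varrho^{2a}/(\zeta^{-a}-1)\in\mathcal O_K$ is a null-homotopy on that summand. ∎

### 4.3 Proof of Proposition 4.1

(a) Let $\mathcal Y^+$ be the generic fibre of the $p$-completion of $Y^+$. It is a perfectoid space over $\operatorname{Spa}(B[1/p],B)$. On $Y^+[1/p]$ the divisors $p^{-e}D_j$ are Cartier, defined locally by roots of local equations. They give a map $\mathcal Y^+\to\sqrt{\mathcal Y}$.

A finite affine cover of $Y$ and (I2) give
$$R\Gamma(\mathcal Y^+,\mathcal G_1)=\mathfrak m_K\otimes_{\mathcal O_K}R\Gamma(Y^+,\mathcal O/\pi)=\mathfrak m_K\otimes_{\mathcal O_K}B/\pi .$$
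By Frobenius, the natural map $t^{-q}B^{\flat\circ\circ}/B^{\flat\circ\circ}\to R\Gamma(\mathcal Y^+,\mathcal G_q)$ is an isomorphism for every $q$. Pulling back to $\mathcal Y^+$ and then mapping to $t^{-q}B^\flat/B^\flat$ proves (a).

(b) Frobenius identifies the statements for different $q$, so take $q=1$. For a quasi-compact open $\mathcal V\subseteq\mathcal Y$, put
$$\mathcal C_m(\mathcal V)=\operatorname{cone}\big(R\Gamma(\sqrt{\mathcal Y}|_{\mathcal V},\mathcal G_1)\to R\Gamma(\mathcal V\cap U_m,\mathcal G_1)\big).$$
We claim that, for each $i$, the inverse system $\{H^i(\mathcal C_m(\mathcal V))\}_m$ is pro-zero. This is a statement about abelian groups. So it does not matter that the decompositions in Lemma 4.2 are not $A$-linear.

Suppose first that $\mathcal V=Z\times\mathbb D^r$ is as in Lemma 4.2. There $g$ is a unit times a monomial in the $w_i$ with positive exponents. Hence the families $\mathcal V\cap U_m$ and $Z\times\mathbb A_m^r$ are mutually cofinal. Pass from $Z\times\sqrt{\mathbb D}^{\,r}$ to $Z\times\mathbb A_m^r$ one factor at a time. At each step the cone is $\mathcal Q_m(Z_m)$, where $Z_m$ is the product of the other factors. The transition map factors as
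$$\mathcal Q_{m+2}(Z_{m+2})\to\mathcal Q_m(Z_{m+2})\to\mathcal Q_m(Z_m),$$
so it is zero by Lemma 4.3. Pro-zero systems form a Serre class, so the claim holds for this $\mathcal V$.

For general $\mathcal V$, use induction on $i$. The claim is trivial for $i<-1$. Assume it in degree $i-1$ for all quasi-compact opens. The Mayer–Vietoris sequence
$$H^{i-1}\mathcal C_m(\mathcal V_1\cap\mathcal V_2)\to H^i\mathcal C_m(\mathcal V_1\cup\mathcal V_2)\to H^i\mathcal C_m(\mathcal V_1)\oplus H^i\mathcal C_m(\mathcal V_2)$$
shows that the claim in degree $i$ passes to finite unions. Every quasi-compact open is a finite union of opens as in Lemma 4.2. This proves the claim.

Now put $\mathcal C_m=\mathcal C_m(\mathcal Y)\in D(\Lambda_1)$. For $i>n$, (3) shows that $H^i(\mathcal C_m)=H^{i+1}(\sqrt{\mathcal Y},\mathcal G_1)$. This system is constant and pro-zero, hence zero. So every $\mathcal C_m$ lies in $D^{[-1,n]}$.

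In $D^{[-1,n]}$, a composite of $n+2$ maps that vanish on cohomology is zero. We can therefore choose $1<m_0<m_1$ such that $\mathcal C_{m_0}\to\mathcal C_1$ and $\mathcal C_{m_1}\to\mathcal C_{m_0}$ are zero in $D(\Lambda_1)$.

The boundary map $\mathcal C_{m_0}\to R\Gamma(\sqrt{\mathcal Y},\mathcal G_1)[1]$ factors through $\mathcal C_1$, so it vanishes. This gives the left inverse. The map $R\Gamma(U_{m_1},\mathcal G_1)\to\mathcal C_{m_0}$ factors through $\mathcal C_{m_1}$, so it also vanishes. This gives the factorization. ∎

## 5. Proof of Theorem A

Suppose $H^d_{\mathfrak m}(A^+)$ has a nonzero almost zero element. Then so does its socle $A^+/\mathfrak mA^+$. So there are $z\in A^+\setminus\mathfrak mA^+$ and $0\ne c\in A$ with $c^\epsilon z\in\mathfrak mA^+$ for all $\epsilon$. Choose $S$ as in §3 with $z\in S$. Lemma 3.2, with $L=k$, gives
$$Jz\subseteq(\pi,x)S_\infty.\tag{5}$$

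The element $\pi^{p-1}z$ is a section of $\mathcal O^{\circ\circ}/\pi^p\mathcal O^{\circ\circ}\cong\mathcal G_p$ on $\mathcal S$. Put
$$\theta=\Big[\frac{\pi^{p-1}z}{x_1\cdots x_n}\Big]\in\mathsf H_p(\mathcal S).$$
Its image in $M$ is $\eta=[z/(tX_1\cdots X_n)]$, where $z$ is read in $B^\flat/t=A^+/\pi$. This class is nonzero, because $t,X$ is a regular sequence and $z\notin\mathfrak mA^+$. We will show that $\eta=0$.

### Step 1. The image of $\theta$ in $\mathsf H_p(U_m)$ is killed by $\mathfrak m_K$, for every $m$

Put $D=\mathcal O^+(U_{m,\infty})/\pi^p$. There is a $\Gamma$-equivariant map $S_\infty\to D$. Since $g$ divides $p^m$ in $\mathcal O^+(U_{m,\infty})$, (2) gives $\mathfrak m_KD\subseteq JD$.

Let $\check C$ denote the augmented Čech complex on $x_1,\dots,x_n$. The ring $A_\infty/\pi^p$ is flat over $A/\pi^p$. So (I3) shows that $J$ kills the cohomology of $\check C(S_\infty/\pi^p)$ in degrees below $n$.

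Let $F\subseteq\check C(S_\infty/\pi^p)$ be the following subcomplex. In degrees below $n$ it is everything. In degree $n$ it consists of the elements whose cohomology class is killed by $J$. Then $F$ is $\Gamma$-stable, and $J$ kills all its cohomology. By (5), it contains the invariant cocycle $\pi^{p-1}z/(x_1\cdots x_n)$.

The map $F\to\check C(D)$ factors $\mathbb Z^n$-equivariantly through $F\otimes^L_{A_\infty/\pi^p}D$, computed with a functorial flat resolution. The cohomology groups of this tensor product are $D$-modules killed by $J$, hence by $\mathfrak m_K$. The ideal $\mathfrak m_K$ is idempotent and $\Gamma$ acts $\mathcal O_K$-linearly. So the cohomology is still killed by $\mathfrak m_K$ after applying $\operatorname{Kos}$.

Therefore $\mathfrak m_K$ kills the image of $\theta$ in $H^n(\operatorname{Kos}\check C(D))$. The map $\mathcal G_p(U_{m,\infty})\to D$ has kernel and cokernel killed by $\mathfrak m_K$, so Step 1 follows.

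Consequently all $t^{1/p^e}$ kill $\theta$ in $\mathsf H(U_m)$. By Proposition 4.1 they kill $\theta$ in $\mathsf H(\sqrt{\mathcal Y})$, and hence they kill $\eta$. So, for every $e\in\mathbb Z$,
$$t\,\varphi^e\theta=0\ \text{ in }\mathsf H(U_m),\qquad\varphi^e\eta\in M[t],\qquad\mathfrak m_K\,\varphi^e\eta=0.\tag{6}$$

### Step 2. A Noetherian model

Take $m_0,m_1$ from Proposition 4.1. Put $m=m_1+1$, $\widetilde E=\widetilde E_m$ and $\widetilde L=\widetilde L_m$.

The ring $\widetilde E$ is finite étale over the ring of a $\Gamma$-stable rational subset of $\operatorname{Spa}(P_\infty[1/t],P_\infty)$. Completed perfection preserves the adic spectrum, its rational subsets, and their categories of finite étale covers ([KL, §3.1]; see also [Sc1, Proposition 6.11 and Lemma 7.5]). So there is a finite étale algebra $E$ over the ring of a rational subset of $\operatorname{Spa}(P[1/t],P)$, with a $\Gamma$-action, such that
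$$\widetilde E=E\,\widehat\otimes_PP_\infty$$
equivariantly. The union $\bigcup_e\varphi^{-e}(E)$ is dense in $\widetilde E$.

The $P$-module $P_\infty$ is topologically free on the monomials
$$(1+t)^{a_0}\prod_i(1+X_i)^{a_i},\qquad a_0,\dots,a_n\in\mathbb Z[1/p]\cap[0,1).$$
The group $\Gamma$ permutes the corresponding summands and preserves the summand $P$. So the projection $P_\infty\to P$ is equivariant. It extends to a continuous, $E$-linear, equivariant retraction $\tau:\widetilde E\to E$.

In particular, $E$ has the subspace topology, and $E^{\circ\circ}=E\cap\widetilde E^{\circ\circ}$ is open and bounded in $E$. Choose an integer $b\ge0$ with $t^b\tau(\widetilde E^{\circ\circ})\subseteq E^{\circ\circ}$. Put $L=E/E^{\circ\circ}\subseteq\widetilde L$. We need three facts.

1. $\widetilde L=\bigcup_e\varphi^{-e}(L)$.
2. There is an equivariant $P$-linear map $\widetilde L\to L$ whose restriction to $L$ is multiplication by $t^b$.
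3. For every $q$, the image $L'_q$ of $L[t^q]$ in $\widetilde L_{m_1}[t^q]$ is a finitely generated $P$-module.

Fact 1 follows from density. For fact 2, use $t^b\tau$.

For fact 3, choose a ring of definition $E_0$ of $E$ that is topologically of finite type over $P$ and lies in $\mathcal O^{\flat+}(U_{m,\infty})$. To obtain one, take the standard ring of definition of the rational subset and adjoin module generators of $E$, scaled by a large power of $t$. The ring $E_0$ is Noetherian and $E^{\circ\circ}$ is bounded. So $L[t^q]=t^{-q}E^{\circ\circ}/E^{\circ\circ}$ is a finite $E_0$-module.

It remains to show that the image of $E_0$ in $\mathcal O^{\flat+}(U_{m_1,\infty})/t^q$ is finite over $P$. It is a finitely generated $P$-algebra, so we need only check integrality. We may do this modulo the nil ideal of topologically nilpotent elements, and there we may untilt.

Modulo topologically nilpotent elements, $\mathcal O^+(U_{m,\infty})$ is integral over $A_\infty[p^m/g]$. On $U_{m_1}$ the function $p^m/g=p\cdot p^{m_1}/g$ is topologically nilpotent. So the image in question is integral over $A_\infty/\mathfrak m_KA_\infty=k[[X]]_{\rm perf}$, hence over $P$. This proves fact 3.

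### Step 3. The Frobenius orbit comes from one finite complex

Let $N$ be a $t$-power torsion $P$-module with a semilinear $\mathbb Z^n$-action. The action extends to the Čech complex $\check C(N)$ on the $X_i$, because $\gamma(X_i)\equiv X_i\pmod t$. Put
$$\mathbf H(N)=H^n(\operatorname{Kos}\check C(N)).$$
This functor is exact in the middle and commutes with filtered colimits. It is also functorial for equivariant Frobenius-semilinear maps. By (3), $\mathbf H(\widetilde L)=\mathsf H(U_m)$.

By fact 1, some $\varphi^{e_0}\theta$ comes from a class $\xi\in\mathbf H(L)$. By (6), $t\varphi^e\xi$ maps to zero in $\mathbf H(\widetilde L)$. Fact 2 then gives
$$t^{b+1}\varphi^e\xi=0\qquad\text{for all }e\ge0 .$$
Fix $q=p^f\ge b+1$. The exact sequence $0\to L[t^q]\to L\xrightarrow{t^q}L\to0$ shows that each $\varphi^e\xi$ lifts to a class $\xi_e\in\mathbf H(L[t^q])$.

The group $\mathbb Z^n$ acts $\Lambda_q$-linearly on $L'_q$, and $P/t^q$ is finite over $\Lambda_q$. By fact 3, $\mathcal L=\operatorname{Kos}(L'_q)$ is a bounded complex of finitely generated $\Lambda_q$-modules. Proposition 4.1 gives morphisms in $D(\Lambda_q)$
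$$\mathcal L\to R\Gamma(U_{m_1},\mathcal G_q)\to R\Gamma(\sqrt{\mathcal Y},\mathcal G_q)\to t^{-q}B^\flat/B^\flat.\tag{7}$$

Consider the image of $\xi_e$ in $\mathsf H(\sqrt{\mathcal Y})$. It has the same restriction to $U_{m_0}$ as $\varphi^{e+e_0}\theta$. By the injectivity in Proposition 4.1(b), the two classes are equal. Hence the image of the map $H^n_{(X^q)}(\mathcal L)\to M$ induced by (7) contains $\varphi^{e+e_0}\eta$ for all $e\ge0$.

### Step 4. Conclusion

View $\mathcal L$ as a complex over $\Lambda_1$ through $\varphi^f:\Lambda_1\cong\Lambda_q$. Compose (7) with
$$\varphi^{-f}:t^{-q}B^\flat/B^\flat\cong t^{-1}B^\flat/B^\flat\cong A^+/\pi .$$
We obtain a morphism $\mathcal L\to A^+/\pi$ in $D(\Lambda_1)$. Its image on $H^n_{(x)}$ contains
$$N=\sum_{e\ge e_0-f}\Lambda_1\,\varphi^e\eta .$$
By (6), $\mathfrak m_K$ kills $N$. By Lemma 3.3, $N$ has finite length. It is $\varphi$-stable, so Lemma 3.1 gives $N=0$. Thus $\eta=0$, a contradiction. This proves Theorem A. ∎

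## 6. Consequences

### Proof of Theorem B

Put $B=\widehat{R^+}$. A prime containing $I$ but not minimal over $I$ contains a further parameter. By (I1), that parameter is a nonzerodivisor on $B/IB$. So the associated primes of $B/IB$ are minimal over $I$, and
$$B/IB\hookrightarrow\bigoplus_{Q\in\operatorname{Min}(I)}(B/IB)_Q .$$
On each summand, $p$ is either nilpotent or invertible. So $B/IB$ has bounded $p$-power torsion. It is also derived $p$-complete, hence $p$-adically separated. That is,
$$IB=\bigcap_N(I,p^N)B.\tag{8}$$

We claim that $B/IB$ has no nonzero almost zero element. Otherwise it has one whose annihilator in $R$ is a minimal prime $Q$ of $I$. This prime has height $r$.

If $p\in Q$, the element is nonzero in $(B/IB)_Q=R_Q^+/IR_Q^+$. This contradicts Theorem A for $R_Q$. In particular, the claim holds for every parameter ideal containing a power of $p$.

If $p\notin Q$, use prime avoidance to choose $w_1,\dots,w_r\in Q$ such that $p,w_1,\dots,w_r$ are parameters. Both $y$ and $w$ are $B$-regular sequences in $Q$. So there are $B$-linear isomorphisms
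$$\operatorname{Hom}_R(R/Q,B/IB)\cong\operatorname{Ext}^r_R(R/Q,B)\cong\operatorname{Hom}_R(R/Q,B/(w)B).$$
Thus $B/(w)B$ has a nonzero almost zero element. By (8) for $(w)$, so does some $B/(w,p^N)B$. This contradicts the previous case and proves the claim.

Now let $z\in I^{epf}$. By (8), $z$ is almost zero in $B/IB$, so $z\in IB$. Conversely, $B/p^N=R^+/p^N$ gives
$$IB\cap R\subseteq R\cap\bigcap_N(I,p^N)R^+\subseteq I^{epf}.$$
This proves the displayed equalities, and also the last assertion of the theorem. The assertion about colons holds because $y_{r+1}$ is a nonzerodivisor on $B/IB$. ∎

### Proof of Corollary C

We use [CLM, Theorem F]. For $\mathfrak m$-primary ideals $I\subseteq I'$ in a complete local domain of mixed characteristic with perfect residue field, it says that $I\mathcal B=I'\mathcal B$ implies $I^{epf}=I'^{epf}$.

Let $I$ be generated by a full system of parameters, and suppose $z\in R^+$ maps into $I\mathcal B$. Apply the cited theorem and then Theorem B to the ring $R[z]$. We get $z\in IR^+$. Passing to the colimit over parameter ideals proves the injectivity.

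The ideal $\tau_{\mathcal B}(R,\Delta)$ is determined by the kernel of a map to $H^d_{\mathfrak m}(\mathcal B)$. That map factors through a fixed map to $H^d_{\mathfrak m}(R^+)$. So the ideal does not depend on $\mathcal B$.

Finally, suppose $R$ is $\mathbb Q$-Gorenstein. Choose a canonical ideal $\omega$ with $\omega^{(a)}=fR$, and put $\mathbf E=H^d_{\mathfrak m}(\omega)$. The map $\omega\otimes R^+\to f^{1/a}R^+$ is an isomorphism in codimension one. So $\mathbf E\otimes R^+\cong H^d_{\mathfrak m}(R^+)$ as $R^+$-modules, and $\mathbf E\otimes R^+\to\mathbf E\otimes\mathcal B$ is injective. If $R$ is a splinter, $\mathbf E\to\mathbf E\otimes R^+$ is also injective. Hence $R\to\mathcal B$ is pure for every $\mathcal B$, which is BCM-regularity. ∎

### Proof of Corollary D

First, the conclusion of Theorem A holds for $R_Q$ whenever $p\in Q$, with no hypothesis on the residue field. Indeed, the base DVR has an integral extension $V'\subseteq R^+$ that is a DVR with perfect residue field. It is excellent because it has characteristic zero. Apply Theorem A at each maximal ideal of $R_Q[V']$, a ring with the same absolute integral closure as $R_Q$.

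We use [BMP2, Theorem A]. For all small $\epsilon=p^{-e}$, the ideal
$$\mathfrak a=\bigcap_Y\operatorname{Tr}\big(p^\epsilon H^0(Y,\omega_{Y/R})\big)$$
is independent of $\epsilon$, and the intersection is attained by one alteration $Y_\epsilon$. Here $Y$ runs over alterations with $p^\epsilon\in\mathcal O_Y$. The formation of $\mathfrak a$ commutes with inverting an element. Clearly $\mathfrak a\subseteq\mathfrak b_Y$ for all $Y$, and $p\,\mathfrak b_{Y_\epsilon}\subseteq\mathfrak a$.

Let $Q\ni p$ have height $h$, and put $\mathbf E=H^h_Q(R_Q)$. Let $s\in H^0(Y,\mathcal O)$. By Grothendieck duality and local duality, the annihilator in $\mathbf E$ of $\operatorname{Tr}(sH^0(Y,\omega_{Y/R}))$ is the kernel of
$$\mathbf E\xrightarrow{\ s\ }H^h_Q(R\Gamma(Y,\mathcal O)_Q).$$
Suppose $\mathfrak a\eta=0$. Applying this to $Y_\epsilon$ and using (I2), we get $p^\epsilon\eta=0$ in $H^h_Q(R_Q^+)$ for all small $\epsilon$. By Theorem A, $\eta$ maps to zero there. Conversely, if $\eta$ maps to zero, it does so in some finite extension $S$ of $R$. It is then killed by $\mathfrak b_{\operatorname{Spec}S}\supseteq\mathfrak a$. Thus
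$$\operatorname{Ann}_{\mathbf E}\mathfrak a=\ker\big(\mathbf E\to H^h_Q(R_Q^+)\big)=\bigcup_Y\operatorname{Ann}_{\mathbf E}\mathfrak b_Y.\tag{9}$$

Choose $Y$ dominating some $Y_\epsilon$ such that $\operatorname{Supp}(\mathfrak b_Y/\mathfrak a)$ is minimal. Suppose this support has a minimal prime $Q$. Then $p\in Q$, and $\operatorname{Ann}_{\mathbf E}\mathfrak a/\operatorname{Ann}_{\mathbf E}\mathfrak b_Y$ has finite length. By (9), some $Y'$ dominating $Y$ has $(\mathfrak b_{Y'})_Q=\mathfrak a_Q$. This contradicts minimality. Therefore $\mathfrak b_Y=\mathfrak a=\tau_{\rm alt}(R)$, which proves the first two assertions.

For $Q\ni p$, (9) shows that $R_Q$ is a splinter exactly when $\mathfrak a\not\subseteq Q$. Normal $\mathbb Q$-algebras are splinters. So the non-splinter locus is the closed set $V(\mathfrak a+pR)$. ∎
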